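# The completely reducible holonomies of torsion-free affine connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Merkulov–Schwachhöfer classification from irreducible to completely reducible holonomy representations, proving both necessity and existence. The list contains a new infinite family, $\mathfrak{gl}(n,\mathbb R)$ acting on $(\mathbb R^n\otimes\det^{1/2})\oplus S^2\mathbb R^{n*}$, which is missing from a classification announced without proof by Bérard Bergery. Each member is realized by a locally unique connection, which is not locally symmetric. We also give indecomposable algebras that satisfy both of Berger's criteria but are not holonomy algebras.

## 1. Introduction and results

A *holonomy algebra* is the linear Lie algebra of the holonomy group of a smooth torsion-free connection on a connected real manifold. Locally symmetric connections are allowed. The *product* of $\mathfrak g'\subset\mathfrak{gl}(V')$ and $\mathfrak g''\subset\mathfrak{gl}(V'')$ is $\mathfrak g'\oplus\mathfrak g''$ acting on $V'\oplus V''$. *Complexification* and *real form* refer to the algebra together with the space on which it acts. Put
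$$K(\mathfrak g)=\{R\in\Lambda^2V^*\otimes\mathfrak g: R(x,y)z+\text{cyclic}=0\},$$
$$K^1(\mathfrak g)=\{D\in V^*\otimes K(\mathfrak g): D_x(y,z)+\text{cyclic}=0\}.$$
*Berger's criteria* are that the values of elements of $K(\mathfrak g)$ span $\mathfrak g$, and that $K^1(\mathfrak g)\neq0$.

### Previous results

Building on work of Berger [Be1, Be2], Bryant [Br1, Br2] and others, Merkulov and Schwachhöfer [MS] classified the irreducible holonomies; see also [Br3, S]. The completely reducible case does not follow, because affine connections have no de Rham decomposition. Representations of the forms $E\oplus E^*$ and $E\oplus E$ were studied in [BBI, K].

The strongest previous statement I know is Bérard Bergery's 2013 announcement [BB] of a list of all completely reducible holonomy algebras. It contains no proofs, and I know of no later proof. Theorem 2 shows that its list is incomplete.

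### The list

Call a complex algebra $\mathfrak l=\mathfrak s\oplus\mathbb C1\subset\mathfrak{gl}(U)$ *Hermitian* if $(\mathfrak s,U)$ is one of:

- $\mathfrak{sl}(p)\oplus\mathfrak{sl}(q)$ on $\mathbb C^p\otimes\mathbb C^q$, with $p,q\ge2$;
- $\mathfrak{sl}(p)$ on $S^2\mathbb C^p$ with $p\ge2$, or on $\Lambda^2\mathbb C^p$ with $p\ge5$;
- $\mathfrak{so}(p)$ on $\mathbb C^p$ with $p\ge5$, $\mathfrak{spin}(10)$ on $\mathbb C^{16}$, or $\mathfrak e_6$ on $\mathbb C^{27}$.

A *block* is a complex linear Lie algebra of one of the following three types.

**Type I.** An irreducible algebra that acts on a line, or satisfies both Berger criteria, or is spanned by the values of an invariant element of $K(\mathfrak g)$. These are classified in [MS] and [Be2].

**Type II.** The algebra $\ker\chi\subset\mathfrak l_1\oplus\dots\oplus\mathfrak l_k$ acting on $V_1\oplus\dots\oplus V_k$, where $k\ge2$, each $\mathfrak l_i$ is Hermitian or equals $\mathfrak{gl}(V_i)$, and $\chi$ is a character that is nonzero on every $\mathfrak l_i$.

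**Type III.** An algebra $\mathfrak s\oplus\mathfrak z$ on $V_1\oplus V_2$ from the table below. Here $E=\mathbb C^n$, $F=\mathbb C^q$, $n,q\ge2$, and $\mathfrak z\subset\mathbb C^2$ acts by scalars on the two summands.

| | $\mathfrak s$ | $V_1$ | $V_2$ | $\mathfrak z$ |
|---|---|---|---|---|
| (a) | $\mathfrak{sl}(E)$ | $E$ | $E$ | any subspace |
| (b) | $\mathfrak{sp}(E)$, $n\ge4$ even | $E$ | $E$ | $0$ |
| (c) | $\mathfrak{sl}(E)$, $n\ge3$ | $E$ | $E^*$ | $0$ or $\mathbb C(1,-1)$ |
| (d) | $[\mathfrak l,\mathfrak l]$, $\mathfrak l$ Hermitian | $U^*$ | $U$ | $\mathbb C(1,-1)$ |
| (e) | $\mathfrak{sl}(E)\oplus\mathfrak{sl}(F)$ | $E$ | $\mathrm{Hom}(F,E)$ | $\mathbb C(q,n+q)$ |
| (f) | $\mathfrak{sl}(E)$ | $E$ | $S^2E$ | $\mathbb C(1,2)$ |
| **(g)** | $\mathfrak{sl}(E)$ | $E$ | $S^2E^*$ | $\mathbb C(n+2,-4)$ |
| (h) | as in (e) or (f), with $n=2$ | $E$ | as in (e) or (f) | $\mathbb C^2$ |

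**Theorem 1.** *Let $N\ge2$. A completely reducible subalgebra $\mathfrak h\subset\mathfrak{gl}(N,\mathbb R)$ is a holonomy algebra if and only if its complexification is a product of blocks.*

This covers every semisimple holonomy algebra. By Clifford's theorem, it also covers the Lie algebra of every irreducible holonomy group, connected or not.

Let $\mathfrak h_n$ be $\mathfrak{gl}(n,\mathbb R)$ acting on $\mathbb R^n\oplus\mathrm{Sym}_n(\mathbb R)$ by
$$A\cdot(x,y)=\big(Ax+\tfrac12(\operatorname{tr}A)x,\ -A^Ty-yA\big).$$
This is the real form of (g).

**Theorem 2.** *Let $n\ge2$. On $\mathbb R^n\times\mathrm{Sym}_n(\mathbb R)$, with coordinates $(a,u)$, put*
$$\theta_1=da,\qquad\theta_2=du-u\,d(aa^T)\,u,\qquad\omega=d(aa^T)\,u.$$
*The connection with $\mathfrak h_n$-valued connection form $\omega$ in the coframe $(\theta_1,\theta_2)$ is torsion-free, is not locally symmetric, and has holonomy algebra $\mathfrak h_n$. Every torsion-free connection with holonomy algebra $\mathfrak h_n$ is, near each point, isomorphic to an open part of this one.*

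**Theorem 3.** *For $q\ge2$, the algebra $\mathfrak{sl}(2,\mathbb R)\oplus\mathfrak{sl}(q,\mathbb R)\oplus\mathbb R(3q,-q-2)$ on $\mathbb R^2\oplus(\mathbb R^2\otimes\mathbb R^q)$ is not a product and satisfies both Berger criteria. It is not a holonomy algebra.*

**Corollary 4.** *For every real subspace $\mathfrak z\subset\mathbb C$ and $n\ge2$, the algebras $\mathfrak{sl}(n,\mathbb R)\oplus\mathfrak z$ and, for even $n$, $\mathfrak{sl}(n/2,\mathbb H)\oplus\mathfrak z$, acting on $\mathbb C^n$, are holonomy algebras.*

Indeed, they are real forms of (a). For $\mathfrak z\not\subset\mathbb R$ they are irreducible, and for $n\ge3$ these are absent from the tables of [MS]. They are listed in [BB], where their existence is tentatively asserted. The case $n=2$ is known [Br3], and holonomy in $SL(m,\mathbb H)U(1)$ was studied by Joyce and Hitchin (see [H]).

### What is new

The new results are the family (g), its uniqueness theorem, Theorem 3, and the corrected classification with its proof.

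Credit for listing type II and rows (a)–(c), (e), (f), (h) belongs to [BB], where the two central weights of (e) and (f) are printed in the opposite order. Row (d) comes from symmetric spaces. The only entries of [BB] with the same semisimple part and summand dimensions as (g) are (10) and (11) of List III-A and their real forms. They have central weights of equal sign and a two-dimensional centre, respectively. Thus (g) is missing for every $n\ge2$.

Type I is taken from the literature and is not reproved.

## 2. Tools

We use the Cartan–Kähler theorem and the following known facts.

**(T1) Ambrose–Singer** [AS]. On the holonomy bundle, the curvature $R$ takes values in $K(\mathfrak h)$ and $\nabla R$ in $K^1(\mathfrak h)$. The values $R(x,y)$ at all frames span $\mathfrak h$.

**(T2)** Suppose an equivariant linear map $\pi$ on $K(\mathfrak h)$ kills every $D_w$ with $D\in K^1(\mathfrak h)$. Then $\pi(R)$ is constant on the holonomy bundle, and hence $\mathfrak h$-invariant. This holds because any two frames of that bundle are joined by a horizontal curve. We use it after complexification.

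**(T3) Prolongations** (Cartan, Kobayashi–Nagano [KN]; see [MS, Table 5]). Let $\mathfrak g^{(1)}$ be the space of linear maps $p:U\to\mathfrak g$ with $p(x)y=p(y)x$. If $\mathfrak g\subset\mathfrak{gl}(U)$ is complex irreducible and $\mathfrak g^{(1)}\ne0$, then either $\mathfrak g$ is Hermitian, or $[\mathfrak g,\mathfrak g]$ is $\mathfrak{sl}(U)$ or $\mathfrak{sp}(U)$. We call the latter case *classical*. For $\dim U\ge4$, we have $(\mathfrak{sp}(U)\oplus\mathbb C1)^{(1)}=\mathfrak{sp}(U)^{(1)}$.

For Hermitian $\mathfrak l$ there is a simple graded algebra $L=L_{-1}\oplus L_0\oplus L_1$ with
$$L_{-1}=U,\qquad L_0=\mathfrak l=[L_1,L_{-1}],\qquad L_1\cong U^*.$$
Moreover $\mathfrak l^{(1)}=L_1$, acting by the bracket, and the second prolongation $\mathfrak l^{(2)}$ vanishes. For $\mathfrak l=\mathfrak{gl}(U)$, the displayed properties hold with $L=\mathfrak{sl}(U\oplus\mathbb C)$. In that case $L_1\subset\mathfrak l^{(1)}$ consists of the maps $p(x)y=\xi(x)y+\xi(y)x$.

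**(T4) Irreducible existence** ([MS] with its addendum; [Br3, Tables I–IV]). If a complex irreducible algebra satisfies both Berger criteria, then it, regarded as a real algebra, and all its real forms are holonomy algebras.

**(T5) Symmetric spaces.** If the values of an invariant element of $K(\mathfrak h)$ span $\mathfrak h$, then $\mathfrak h$ is the holonomy algebra of a symmetric space. This hypothesis passes to real forms, because spanning is a Zariski-open condition on the invariant elements.

**Lemma 5.** *The real forms of products of blocks are the products whose factors are real forms of blocks or blocks regarded as real algebras.*

*Proof.* Split off the trivial submodule, which is conjugation-stable. The associative algebra $\mathcal A$ generated by $\mathfrak g$ then contains $1$.

Factors correspond to idempotents $P$ that commute with $\mathfrak g$ and satisfy $P\mathfrak g\subset\mathfrak g$. Such a $P$ lies in the centre of $\mathcal A$. These idempotents therefore commute, and there is a unique finest product decomposition.

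Each $P$ is $0$ or $1$ on each irreducible summand, so blocks are indecomposable. Conjugation therefore permutes the blocks. A fixed block gives a real form, and an exchanged pair gives a block regarded as real. ∎

## 3. Four families of curvature tensors

A *mixed tensor* on $V_1\oplus V_2$ is a bilinear map $m:V_1\times V_2\to\mathfrak{gl}(V_1)\oplus\mathfrak{gl}(V_2)$ such that
$$m(x,y)x'=m(x',y)x,\qquad m(x,y)y'=m(x,y')y.\tag{1}$$
Here and below, $x,x'\in V_1$ and $y,y'\in V_2$. Equivalently, the tensor given by $R(x,y)=m(x,y)$ and $R(V_i,V_i)=0$ satisfies the first Bianchi identity.

Let $L$ be $\mathfrak{sl}(E\oplus F)$, or let $L$ be $\mathfrak{sp}(E\oplus F)$ or $\mathfrak{so}(E\oplus F)$ with $F=E^*$. Grade $L$ by matrix blocks. Elements of $\mathfrak l=L_0$ are pairs $(A,B)\in\mathfrak{gl}(E)\oplus\mathfrak{gl}(F)$. There are two choices of $U=L_{-1}$.

- *Positive:* $U=\mathrm{Hom}(F,E)$, $S^2E$ or $\Lambda^2E$. For $w\in L_1$ and $y\in U$, the $A$-component of $[w,y]$ is $-yw$.
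- *Negative:* $U=\mathrm{Hom}(E,F)$, $S^2E^*$ or $\Lambda^2E^*$. The $A$-component of $[w,y]$ is $wy$.

Let $\mathfrak l$ act on $V_2=U$ naturally and on $V_1=E$ by $A+c\operatorname{tr}A$. For $\varphi\in\mathrm{Hom}(E,L_1)$ put
$$m_\varphi(x,y)=[\varphi(x),y].$$
The second identity in (1) is automatic. The last column below shows that the first holds for $\varphi\in\mathcal K$.

| | $U$ | $c$ | $\mathcal K$ | $m_\varphi(x,y)x'$ |
|---|---|---|---|---|
| (e) | $\mathrm{Hom}(F,E)$ | $0$ | $\varphi(x)x'=\varphi(x')x$ | $-y\varphi(x)x'$ |
| (f) | $S^2E$ | $0$ | $\varphi(x)x'=\varphi(x')x$ | $-y\varphi(x)x'$ |
| (g) | $S^2E^*$ | $\frac12$ | $\varphi(x)=xv^T+vx^T$, $v\in E$ | $y(v,x')x+y(v,x)x'+y(x,x')v$ |
| (★) | $\mathrm{Hom}(E,F)$ | $1$ | $\varphi(x)=x\otimes b$, $b\in F^*$ | $b(yx')x+b(yx)x'$ |

In each row the elements $\varphi(x)$ span $L_1$, so the values of the $m_\varphi$ span the given copy of $\mathfrak l$. The first three copies are the blocks with the same labels. The fourth has centre $\mathbb C(q(n+1),-n-q)$.

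**The case $n=2$.** Here $E\cong E^*$ under $\mathfrak{sl}(E)$. Thus (e) and (★) have the same underlying $\mathfrak s$-module, and so do (f) and (g). For each pair, the two spaces $\mathcal K$ are the two inequivalent irreducible summands of $\mathrm{Hom}(E,L_1)$. Their dimensions are $3q$ and $q$, or $4$ and $2$. The two algebras in a pair are distinct and have codimension one in (h).

For (h) we therefore put $\mathcal K=\mathrm{Hom}(E,L_1)$ and define $m_\varphi$ by linearity. Its action on $U$ is still $[\varphi(x),y]$, and the values of the $m_\varphi$ span (h).

## 4. Necessity in Theorem 1

Pass to the universal cover, and let $\mathfrak g\subset\mathfrak{gl}(V)$ be the complexified holonomy algebra. Write $V=\bigoplus V_i$ with $V_i$ irreducible. Then $\mathfrak g=\mathfrak s\oplus\mathfrak z$, where $\mathfrak s$ is semisimple and $\mathfrak z$ acts by scalars on each $V_i$. Put $\mathfrak g_i=\mathfrak g|_{V_i}$.

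Separating components in the first Bianchi identity gives two facts for $R\in K(\mathfrak g)$ (compare [K]). They hold for any invariant decomposition.

**(B1)** $R(V_i,V_j)$ acts trivially on $V_k$ for $k\notin\{i,j\}$.

**(B2)** For $y\in V_j$ with $j\ne i$, the map $x\mapsto R(x,y)|_{V_i}$ lies in $\mathfrak g_i^{(1)}$.

**Lemma 6.** *Let $\mathfrak a$ be a simple ideal acting nontrivially on $V_i$, with irreducible constituents of dimension $d$. Let $\mathfrak c$ be its centralizer in $\mathfrak g$. Then $(\mathfrak c|_{V_i})^{(1)}=0$. If $d\ge3$, then also $K(\mathfrak c|_{V_i})=0$.*

*Proof.* As a $\mathfrak c$-module, $V_i$ is a sum of $d\ge2$ copies of one module. For $x,x'$ in different copies, $p(x)x'=p(x')x$ forces both sides to vanish. Hence $p(x)$ vanishes on one copy, and so on all of them. The second claim follows in the same way from (B1). ∎

### 4.1. A shared simple ideal splits off two summands

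Suppose a simple ideal $\mathfrak a$ acts nontrivially on both $V_1$ and $V_2$. We have $\mathfrak g=\mathfrak a\oplus\mathfrak c$, and every element acting trivially on $V_1$ or on $V_2$ lies in $\mathfrak c$. By (B1), $R(V_i,V_j)\subset\mathfrak c$ unless $\{i,j\}=\{1,2\}$.

For $j>2$, (B2) and Lemma 6 now show that $R(V_1\oplus V_2,V_j)$ acts only on $V_j$. By (T1), $\mathfrak g$ is the product of an algebra $\mathfrak g_{12}$ on $V_1\oplus V_2$ and an algebra on the remaining summands.

Let $m=R|_{V_1\times V_2}$ be the mixed part of $R$. By (T1), its $\mathfrak a$-component is nonzero at some frame. So $\mathfrak g_1$ and $\mathfrak g_2$ have nonzero prolongations. Lemma 6 gives two further facts for all $R\in K(\mathfrak g)$.

**(B3)** $m$ is determined by its action on either summand.

**(B4)** For $i=1,2$, we have $R(V_i,V_i)=0$ unless the $\mathfrak a$-constituents of $V_i$ have dimension two.

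For $D\in K^1(\mathfrak g)$, let $m^w$ be the mixed part of $D_w$. The second Bianchi identity gives $m^w=0$ for $w\in V_j$, $j>2$. It also gives
$$m^x(x',y)=m^{x'}(x,y)\ \text{ on }V_2,\qquad m^y(x,y')=m^{y'}(x,y)\ \text{ on }V_1.\tag{2}$$
If all $R(V_1,V_1)$ vanish, the first identity holds on $V_1$ as well. The analogous statement holds for the second.

### 4.2. The factor $\mathfrak g_{12}$ has type III

**Case 1: both summands are classical.** The semisimple part of $\mathfrak g_{12}$ is then $\mathfrak a$.

If $\mathfrak a=\mathfrak{sp}(E)$ with $n\ge4$, then $m$ is trace-free on both summands by (T3). With (B4), this gives (b). If $\mathfrak a=\mathfrak{sl}(E)$ and both summands are $E$, we are in (a).

There remains $E\oplus E^*$ with $n\ge3$. Write $m=(A,-A^T+\beta)$, where $\beta$ is a scalar-valued bilinear form. Skew-symmetrizing (1) in both pairs of arguments gives
$$\beta(x,\xi)\eta(x')-\beta(x',\xi)\eta(x)-\beta(x,\eta)\xi(x')+\beta(x',\eta)\xi(x)=0.$$
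Contracting $x'$ with $\eta$ gives $(n-2)\beta+(\operatorname{tr}\beta)\,\mathrm{id}=0$, so $\beta=0$. With (B4), this gives (c).

**Case 2: $V_1=E$ is classical and $\mathfrak g_2=\mathfrak l$ is Hermitian on $V_2=U$.** By (B2), $m(x,y)|_U=[\varphi(x),y]$ for some $\varphi\in\mathrm{Hom}(E,L_1)$. The maps $\varphi$ arising from $K(\mathfrak g)$ form a nonzero submodule.

If $\mathfrak a$ is symplectic with $n\ge4$, the list of Hermitian algebras forces $\mathfrak a=\mathfrak{so}(5)$ and $U=\mathbb C^5$, with $E$ the spin module. By (T3), $m(x,y)$ acts on $E$ as a fixed nonzero multiple of $\varphi(x)\wedge y$.

For non-null $y$, this operator exchanges the eigenspaces $E^\pm$ of Clifford multiplication by $y$. For $x\in E^+$ and $x'\in E^-$, the two sides of the first identity in (1) lie in different eigenspaces, so both vanish. Clifford multiplication $y^\perp\to\mathrm{Hom}(E^\mp,E^\pm)$ is injective. Hence $\varphi(x)\wedge y=0$ for all $x$ and all non-null $y$. So $\varphi=0$, a contradiction.

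Thus $\mathfrak a=\mathfrak{sl}(E)$, and $U$ is one of the six modules of §3. The exterior squares occur for $n\ge4$, which includes $\mathfrak{so}(6)$ on $\mathbb C^6$. Write
$$m(x,y)|_E=A(x,y)+\alpha(x,y),$$
where $A(x,y)$ is the $A$-component of $[\varphi(x),y]$ and $\alpha$ is scalar.

*Positive modules, $n\ge3$.* Elements $y$ of minimal nonzero rank span $U$, and their images have codimension at least two. For such $y$, (1) gives
$$\alpha(x,y)x'\equiv\alpha(x',y)x\pmod{\operatorname{im}y}.$$
Hence $\alpha=0$, and then $\varphi(x)x'=\varphi(x')x$. For $U=\Lambda^2E$, the trilinear form $\varphi$ is symmetric in its first two arguments and skew in its last two, so it vanishes. The other two modules give (e) and (f), by (B4).

*Negative modules, $n\ge3$.* Now (1) implies
$$\varphi(x)yx'-\varphi(x')yx\in\operatorname{span}(x,x').\tag{3}$$
The $\mathfrak s$-module $E^*\otimes L_1$ is the sum of two inequivalent irreducible modules, its trace-free part and its trace part.

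The trace-free part contains $\varphi=e^n\otimes w$, where $w\ne0$ has image in $\operatorname{span}(e_1,\dots,e_{n-2})$. This violates (3) for $x=e_n$, $x'=e_{n-1}$ and any $y$ with $wye_{n-1}\ne0$. So only the trace part can occur.

For $U=\Lambda^2E^*$, the trace part consists of the maps $\varphi(x)=xv^T-vx^T$. The expression in (3) is then $-2(x^Tyx')v$ modulo $x,x'$, which forces $v=0$. The other two modules give (g) and (★), by (B3) and (B4).

*The case $n=2$.* The module of maps $\varphi$ contains one of the two irreducible summands of $\mathrm{Hom}(E,L_1)$. By (B3), $\mathfrak g_{12}$ contains one of (e), (f), (g), (★). It is contained in (h), so it equals one of these five algebras.

*Exclusion of (★).* The first identity in (2) reads $x'\otimes b^x=x\otimes b^{x'}$, so $b^x=0$. The second gives $b^y\circ y'=b^{y'}\circ y$. Taking $y,y'$ of rank one with different kernels shows that $b^y=0$.

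By (T2), the mixed part of the curvature is invariant. In particular $b$ is $\mathfrak{sl}(F)$-invariant, so $b=0$. This contradicts $m\neq0$.

**Case 3: both summands are Hermitian.** Write
$$m(x,y)|_{V_2}=[\varphi(x),y],\qquad m(x,y)|_{V_1}=[\psi(y),x].$$
We claim that $m^x=0$ for $x\in V_1$.

If all $R(V_1,V_1)$ vanish, then $(x,x')\mapsto m^x(x',y)|_{V_1}$ belongs to $\mathfrak g_1^{(2)}=0$, and (B3) proves the claim.

Otherwise, (B4) gives $\mathfrak a=\mathfrak{sl}(E)$ with $n=2$ and $V_1=\mathrm{Hom}(F_1,E)$. Also, $V_2$ is $\mathrm{Hom}(F_2,E)$ or $S^2E$. Comparing $\mathfrak a$-components shows that $x\psi(y)-y\varphi(x)$ is scalar.

Let $x,y$ have rank one and different images. Then $y\varphi(x)$ maps $\operatorname{im}x$ into $\operatorname{im}x\cap\operatorname{im}y=0$. For fixed $x$, such $y$ span $V_2$. Therefore $\varphi(e\otimes f)e=0$ for all $e\in E$ and $f\in F_1^*$.

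If $V_2=S^2E$, the form $\varphi(e\otimes f)(e',e'')$ is skew in $e,e'$ and symmetric in $e',e''$. It vanishes, a contradiction. Hence $V_2=\mathrm{Hom}(F_2,E)$ and
$$\varphi(e\otimes f)e'=\det(e,e')\,Bf$$
for some linear map $B:F_1^*\to F_2$. By (2), $\varphi^x(x')=\varphi^{x'}(x)$. Put $x=e\otimes f$ and apply both sides to $e$. The right side vanishes for every $x'$, so $B^x=0$. This proves the claim.

By symmetry, $m^y=0$ for $y\in V_2$. By (T2), $m$ is invariant. Thus $\varphi:V_1\to V_2^*$ is a nonzero $\mathfrak g$-map, hence an isomorphism. This gives (d).

### 4.3. The remaining summands

Remove all the factors found in §4.1. Each remaining simple ideal acts on just one summand. So the remaining algebra is $\bigoplus\mathfrak s_i\oplus\mathfrak z$, with $\mathfrak s_i\subset\mathfrak{sl}(V_i)$ and $\mathfrak z\subset\bigoplus\mathbb C1_{V_i}$.

If $1_{V_i}\in\mathfrak z$, then $\mathfrak g_i$ splits off as an irreducible factor. Remove these factors too. By (B1) and (T1), the remaining centre is spanned by central components of operators $R(V_i,V_j)$, each with exactly two nonzero coordinates. Join $i$ and $j$ whenever such a component occurs. The algebra is the product over the connected components of this graph. Isolated vertices give irreducible factors.

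On a component with $k\ge2$ vertices, a spanning tree gives $k-1$ independent central vectors. The centre contains no $1_{V_i}$, so it is a hyperplane whose equation has no zero coefficient. By (B2), each $\mathfrak g_i^{(1)}$ contains a map whose values are not all trace-free. By (T3), $\mathfrak g_i$ is Hermitian or equals $\mathfrak{gl}(V_i)$. So the component has type II.

Finally, let $\mathfrak g_i$ be an irreducible factor with $\dim V_i\ge2$. It is spanned by values of $K(\mathfrak g_i)$ and of $\mathfrak g_i^{(1)}$. For $p\in\mathfrak g_i^{(1)}$ and $\xi\in V_i^*$,
$$\xi\wedge p\in K(\mathfrak g_i),\qquad \xi\otimes(\xi\wedge p)\in K^1(\mathfrak g_i).$$
The values of the tensors $\xi\wedge p$ span $\operatorname{im}p$, so the first Berger criterion holds.

If the second criterion fails, then $\mathfrak g_i^{(1)}=0$. By (B2), the second Bianchi identity and (T2), the restriction $R|_{\Lambda^2V_i}$ is then constant and invariant, and its values span $\mathfrak g_i$. In either case the factor has type I. This proves necessity. ∎

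## 5. Existence in Theorem 1

A $V$-valued coframe $\theta$ and an $\mathfrak h$-valued form $\omega$ with $d\theta+\omega\wedge\theta=0$ define a torsion-free connection. Its holonomy algebra lies in $\mathfrak h$, and its curvature is $\Omega=d\omega+\omega\wedge\omega$.

We construct connections for the real forms of the blocks. The same constructions, carried out holomorphically, realize the blocks themselves as real holonomy algebras.

Type I in dimension at least two is covered by (T4) and (T5). Row (d), and row (c) with $\mathfrak z\neq0$, follow from (T5) applied to the symmetric pairs $(L,L_0)$.

### 5.1. Type II

The summands $V_i$ are pairwise inequivalent, except when $\mathfrak g=\mathbb C1$ on $\mathbb C^2$, in which case we choose them real. So conjugation permutes the summands. It preserves $\mathfrak l=\bigoplus\mathfrak l_i$ and the sum $L_1\subset\mathfrak l^{(1)}$ of the spaces in (T3). We may scale $\chi$ to be real.

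The map $p\mapsto\chi\circ p$ from $L_1$ to $V^*$ is equivariant, and it is nonzero on each summand. It is therefore an isomorphism; write $\xi\mapsto p_\xi$ for its inverse. For a function $f$ on the real vector space, put
$$\theta=dx,\qquad\omega=p_{df}(dx).$$
This connection is torsion-free. Since $\chi(\omega)=df$, its curvature lies in the ideal $\ker\chi$, and hence so does its holonomy algebra. At a critical point of $f$ with Hessian $H$, the curvature is
$$R_H(x,y)=p_{Hx}(y)-p_{Hy}(x).$$

The complex span of these values, over all $H$, is an ideal of $\mathfrak l$. Take $x\in V_i$, $y\in V_j$ and $H\in V_i^*\odot V_j^*$ with $i\ne j$. The two terms then lie in $\mathfrak l_j$ and $\mathfrak l_i$ respectively. So the ideal projects onto each $\mathfrak l_j$, and therefore contains $[\mathfrak l,\mathfrak l]$. Taking $H(x,y)\ne0$ shows that it contains a nonzero central vector supported on any prescribed pair $\{i,j\}$. It thus equals $\ker\chi$.

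Choose a polynomial $f$ and finitely many of its critical points whose Hessians span $S^2V^*$, and replace $f$ by $\varepsilon f$. The curvatures at these points become $\varepsilon R_H$. Parallel transport from these points to the origin along segments tends to the identity as $\varepsilon\to0$. For small $\varepsilon\neq0$, the transported curvature values therefore span the real form of $\ker\chi$.

### 5.2. Rows (e)–(h)

These blocks have only the split real form. Indeed, the summands have different dimensions, so conjugation preserves both. It gives real structures on $E$ and on the multiplicity space of the $\mathfrak{sl}(E)$-module $V_2$. We may therefore work with §3 over $\mathbb R$.

Choose a polynomial map $f:E\to L_1$ whose differentials $df_a$ lie in $\mathcal K$ and span $\mathcal K$:

- for (e), the differential of a suitable polynomial map $E\to F$;
- for (f), the Hessian of a suitable polynomial function;
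- for (g), the map $f(a)=aa^T$;
- for (h), a suitable polynomial map with no constraint.

The suitable polynomials are obtained by prescribing jets at finitely many points. On $E\times U$, with coordinates $(a,u)$, put
$$\theta_1=da,\qquad\theta_2=du+\tfrac12[[df,u],u],\qquad\omega=m_{df_a}(da,u).\tag{4}$$
The pair $(\theta_1,\theta_2)$ is a coframe. By (1), $d\theta_1+\omega\wedge\theta_1=0$.

The Maurer–Cartan form of $\exp(f(a))\exp(u)$ is
$$df+[df,u]+\theta_2.$$
The degree $-1$ part of the Maurer–Cartan equation is $d\theta_2+\omega\wedge\theta_2=0$. So the connection is torsion-free.

Along $u=0$ we have $\omega=0$, so the frame is parallel there. The curvature at $(a,0)$ satisfies $\Omega(x,y)=-m_{df_a}(x,y)$. By §3 these values span the whole algebra, which is therefore the holonomy algebra.

### 5.3. Rows (a), (b), and (c) with $\mathfrak z=0$

We use a variant of Bryant's Cartan–Kähler method [Br1]. The extra forms $\Phi$ below let us treat all the centres in (a) at once.

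Let $N=\dim V$, let $\zeta:\mathfrak g\to\mathfrak g/[\mathfrak g,\mathfrak g]$ be the projection, and let $\Phi$ be a $\mathfrak g$-invariant space of exterior forms on $V$, possibly zero. Put
$$K_\Phi=\{R\in K(\mathfrak g):\zeta(R)\wedge\Phi=0\}.$$
For a subspace $W\subset V$, let $d(W)$ be the dimension of the space of linear maps $p:W\to\mathfrak g$ such that
$$p(v)v'=p(v')v\quad(v,v'\in W),\qquad\zeta(p)\wedge\Phi|_W=0.\tag{5}$$

**Lemma 7.** *Suppose that some complete flag $(W_k)$ satisfies $\sum_{k<N}d(W_k)\le\dim K_\Phi$, and that the values of some $R\in K_\Phi$ generate $\mathfrak g$. Then $\mathfrak g$ is a holonomy algebra, as is every real form $\mathfrak h$ whose conjugation preserves $\Phi$.*

*Proof.* The hypotheses are Zariski-open in the flag and in $R$, so we may take both real. We now work over $\mathbb R$.

On $V\times GL(V)\times(V^*\otimes\mathfrak h)$, with coordinates $(x,e,\Gamma)$, put $\theta=e\,dx$ and $\omega=\Gamma(dx)$. Consider the ideal generated by the components of
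$$T=d\theta+\omega\wedge\theta,\qquad\Omega\wedge\theta,\qquad\zeta(\Omega)\wedge\eta(\theta)\quad(\eta\in\Phi).$$
It is differentially closed, by the Bianchi identities and the invariance of $\Phi$.

Consider $N$-planes on which $dx$ is an isomorphism. The equation $T=0$ imposes $N\binom N2$ independent affine conditions on $de$. The other generators say that $\Omega$, expressed in the coframe $\theta$, lies in $K_\Phi$. So the integral elements form a smooth manifold of codimension
$$(N+\dim\mathfrak h)\tbinom N2-\dim K_\Phi.$$

Choose an integral element at $(0,1,0)$ with $\Omega=R$, and lift the flag to it. On vertical vectors $(\dot e,\dot\Gamma)$, the polar equations of the $k$-th flag member include $\dot e|_{W_k}=0$ and equations (5) for $\dot\Gamma|_{W_k}$. Their rank $c_k$ therefore satisfies
$$c_k\ge k(N+\dim\mathfrak h)-d(W_k).$$
So $\sum_{k<N}c_k$ is at least the codimension above. By Cartan's inequality and test [BCG, Ch. III], equality holds and the integral element is ordinary.

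The Cartan–Kähler theorem gives an integral manifold tangent to it. This is a torsion-free connection with holonomy in $\mathfrak h$ and curvature $R$ at the origin. Its holonomy algebra is therefore $\mathfrak h$. The holomorphic case is identical. ∎

**A flag for (a) and (b).** Choose a basis $e_i$ of $E$ and distinct scalars $t_i$. Put
$$v_i=(e_i,t_ie_i)\quad(1\le i\le n),\qquad v_{n+1}=(0,e_1+\dots+e_n).$$
Let $W_k=\operatorname{span}(v_1,\dots,v_k)$ for $k\le n+1$, and complete the flag arbitrarily.

Suppose $p$ takes values in the diagonal copy of $\mathfrak{gl}(E)$. For $k\le n$, the first equation in (5) is equivalent to
$$p(v_i)e_j=0\qquad(i\ne j,\ \ i,j\le k).\tag{6}$$
On $W_{n+1}$, the first components of $p(v_{n+1})v_i=p(v_i)v_{n+1}$ give $p(v_{n+1})=0$. The second components and (6) then give $p(v_i)=0$.

Note also that any solution of (5) on a larger $W_k$ that vanishes on $W_{n+1}$ is zero. Its values kill $W_{n+1}$, which projects onto both summands.

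**Row (b).** Take $\Phi=0$. Since $\mathfrak{sp}(E)\cong S^2E^*$, equation (6) gives $d(W_k)=k\binom{n-k+2}2$ for $k\le n$. The later terms vanish, so the sum is $\binom{n+3}4=\dim S^4E^*$.

Each $Q\in S^4E^*$ gives a mixed tensor $m(x,y)=Q(x,y,\cdot,\cdot)$. If $Q$ is the square of a nondegenerate quadratic form, these values span $S^2E^*$. So Lemma 7 applies.

**Row (a).** Put $r=\dim\mathfrak z$. Let $\Phi$ be the space of $\mathfrak{sl}(E)$-invariant $n$-forms on $E\oplus E$. Every conjugation preserving $\mathfrak g$ preserves $\Phi$. By the first fundamental theorem for $SL(E)$, it is spanned by the forms
$$\eta_t=(\pi_2-t\pi_1)^*\det,$$
where $\pi_1,\pi_2$ are the projections to $E$.

On $W_{n+1}$, the map $\pi_2-t\pi_1$ is onto. Its kernel is $\mathbb Cv_i$ when $t=t_i$, and is not contained in $W_n$ for other $t$. These kernels span $W_{n+1}$. Hence a covector $\xi$ on $W_{n+1}$ with $\xi\wedge\eta_t=0$ for all $t$ is zero.

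Thus (5) forces $\zeta(p)=0$ on $W_{n+1}$, and so $d(W_k)=0$ for $k>n$. For $k\le n$, (6) gives $d(W_k)\le k\big(n(n-k+1)-1+r\big)$. Therefore
$$\sum_k d(W_k)\le n\tbinom{n+2}3+(r-1)\tbinom{n+1}2.\tag{7}$$

For $S\in S^3E^*\otimes E$ and $b\in S^2E^*$, define a mixed tensor by
$$m(x,y)=\big(A,\ A+b(x,y)\big),\qquad A=S(x,y,\cdot)+y\otimes b(x,\cdot).$$
These tensors form a space of dimension $n\binom{n+2}3+\binom{n+1}2$. Their two traces are $\operatorname{tr}S+b$ and $\operatorname{tr}S+(n+1)b$, which form an arbitrary pair of symmetric forms. So those with central part in $\mathfrak z$ form a space $K'$ whose dimension is the right side of (7).

For a symmetric form $\beta$ we have $\beta(\pi_1\wedge\pi_2)=\beta(\pi_1\wedge(\pi_2-t\pi_1))$, whose wedge product with $\eta_t$ is zero. Hence $K'\subset K_\Phi$.

Some element of $K'$ has central values spanning $\mathfrak z$. Another, given by $b=0$ and $S=\sum_{i\bmod n}(e^i)^3\otimes e_{i+1}$, has the matrices $e_{i+1}\otimes e^i$ among its values, and these generate $\mathfrak{sl}(E)$. The values of a generic element of $K'$ therefore generate a subalgebra that projects onto both $\mathfrak z$ and $\mathfrak{sl}(E)$. Such a subalgebra is $\mathfrak g$. So Lemma 7 applies.

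**Row (c), $\mathfrak z=0$.** Take $\Phi=0$. The trace-free tensors in $S^2E^*\otimes S^2E$ are mixed tensors, so $\dim K(\mathfrak g)\ge\binom{n+1}2^2-n^2$. The values of $\sum_{i\bmod n}(e^i)^2\otimes e_{i+1}^2$ generate $\mathfrak{sl}(E)$.

Use the flag given by $v_i=(e_i,e^i)$ and $v_{n+i}=(e_i,0)$ for $1\le i\le n$. Put $P_i=p(v_i)$. For $k\le n$, equation (5) says
$$P_ie_j=P_je_i,\qquad P_i^Te_j=P_j^Te_i\qquad(i,j\le k).$$
The entries with all three indices at most $k$ form a symmetric cubic. The other entries contribute $2(n-k)\binom{k+1}2+k(n-k)^2$ parameters. The $k$ trace conditions are independent, so
$$d(W_k)=\tbinom{k+2}3+(n+1)k(n-k)-k.$$

For $k=n+j$, the additional equations give $p(v_{n+i})=0$ and $P_le_i=0$ for all $l$ and all $i\le j$. Thus $d(W_{n+j})=\binom{n-j+2}3-(n-j)$. The total is
$$\tbinom{n+3}4+\tbinom{n+2}4+(n+1)\tbinom{n+1}3-n^2=\tbinom{n+1}2^2-n^2.$$
So Lemma 7 applies.

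### 5.4. Products and one-dimensional blocks

Product connections realize products of holonomy algebras, and flat space realizes trivial factors. By Lemma 5, only factors $\mathfrak{gl}(1,\mathbb C)$ and $\mathfrak{gl}(1,\mathbb R)$ remain.

The first is realized by $\theta=dz$ and $\omega=\bar z^2dz$. The product $\mathfrak{gl}(1,\mathbb R)^2$ is realized by $\theta=(ds,dt)$ and $\omega=\operatorname{diag}(t^2ds,s^2dt)$.

Suppose $M$ has positive dimension and holonomy algebra $\mathfrak h'$. Choose a nonconstant function $f$ on $M$. On $M\times\mathbb R$, extend the connection by the coframe element $dt$ with connection form $f\,dt$. The result is torsion-free, and its additional curvature is $df\wedge dt$. Its holonomy algebra is $\mathfrak h'\times\mathfrak{gl}(1,\mathbb R)$.

Since $N\ge2$, these constructions cover every case. Theorem 1 is proved. ∎

## 6. Proofs of Theorems 2 and 3

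**Proof of Theorem 2.** The stated connection is (4) for $f(a)=aa^T$. So it is torsion-free with holonomy algebra $\mathfrak h_n$. The degree zero part of the Maurer–Cartan equation gives its curvature:
$$R(x,y)=-(xv^T+vx^T)y,\qquad R(V_i,V_i)=0,\tag{8}$$
with $v=a$. The curvature vanishes exactly where $a=0$, so it is not parallel.

Now take any torsion-free connection with holonomy algebra $\mathfrak h_n$, and work on the holonomy bundle of its universal cover. Since $\mathfrak h_n$ acts faithfully on each summand, (B1) gives $R(V_i,V_i)=0$. By Case 2 of §4.2, the curvature has the form (8) for some $\mathbb R^n$-valued function $v$. For $n=2$, the other summand of $\mathrm{Hom}(E,L_1)$ is excluded because its values span (f).

The vector $v$ transforms under $A-\frac12\operatorname{tr}A$. The second identity in (2) now holds on $V_2$ too, so $\mathfrak l^{(2)}=0$ gives $\nabla_yv=0$. The first identity reads $x'\odot\nabla_xv=x\odot\nabla_{x'}v$. It gives $\nabla_xv=\lambda x$ for a function $\lambda$. Hence
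$$dv=-(\omega-\tfrac12\operatorname{tr}\omega)v+\lambda\theta_1.\tag{9}$$
Differentiating gives
$$(\Omega-\tfrac12\operatorname{tr}\Omega)v=(d\lambda-\lambda\operatorname{tr}\omega)\wedge\theta_1.$$
By (8), the left side equals $\theta_2(v,v)\wedge\theta_1$. Since $n\ge2$,
$$d\lambda=\lambda\operatorname{tr}\omega+\theta_2(v,v).\tag{10}$$

The torsion equation and (8)–(10) express $d\theta$, $d\omega$, $dv$ and $d\lambda$ in the coframe $(\theta,\omega)$, with coefficients depending only on $(v,\lambda)$. By Cartan's uniqueness theorem, the value of $(v,\lambda)$ at a point determines the germ of the coframe up to diffeomorphism. Indeed, in exponential coordinates these equations determine the functions and the coframe by ordinary differential equations along rays. The germ of the coframe determines the germ of the connection.

If $(v,\lambda)$ vanishes at one point, then (9) and (10) make it vanish everywhere, and the connection is flat. So $(v,\lambda)$ is nowhere zero.

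In the explicit frame of the model, (9) gives
$$(v,\lambda)=(a,\ 1+a^Tua).$$
This takes every value with $v\ne0$, and also the value $(0,1)$. When $v=0$, the holonomy group rescales $\lambda$ by any positive factor. Replacing $\theta_2$ by $-\theta_2$ changes $(v,\lambda)$ to $(-v,-\lambda)$ without changing the connection. Thus every possible germ occurs in the model. ∎

**Proof of Theorem 3.** The complexification is (★) with $n=2$. It is not a product, because $\mathfrak{sl}(2)$ acts on both summands. It satisfies the first Berger criterion by §3.

The ideal $\mathfrak{sl}(F)$ acts trivially on $V_1$ and diagonally on $V_2=F\oplus F$. Let $f_i$ be a basis of $F$, and put $S=(f^1)^4\otimes f_2\in S^4F^*\otimes F$. For $s,s'$ in the first copy of $F$ and $t$ in the second, set
$$D_s(s',t)=-D_s(t,s')=S(s,s',t,\cdot)\in\mathfrak{sl}(F).$$
Set all other components equal to zero. The symmetry of $S$ gives both Bianchi identities, so $K^1\ne0$.

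Finally, (★) was excluded in §4.2, so the algebra is not a holonomy algebra. ∎
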